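\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathrm e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\arcsinh}{arcsinh}
\DeclareMathOperator{\arccosh}{arccosh}

\begin{document}

\title[The volume-weighted six-vertex model]{Limit shape and arctic curve of the volume-weighted six-vertex model with domain wall boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the six-vertex model on an $n\times n$ square with domain wall boundary conditions, arbitrary positive weights $a,b,c$, and an extra weight $q^{\rm volume}$ with $q^n\neq1$ fixed. We prove that it has a limit shape, which we express as a minimax Legendre transform of the solution of a Monge--Amp\`ere equation. The formula is valid for every convex surface tension and uses no integrability. For $\Delta<1$ and every value of $q^n$, we deduce that there are four frozen corners and a convex arctic curve, made of envelopes of translates of explicit curves, and that the exactly frozen regions of the lattice model converge to these corners. This covers $q$-weighted alternating sign matrices. In the ferroelectric regime we find a melting transition at $q^{\pm n}=(\Delta+\sqrt{\Delta^2-1})^2$.
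\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Boundary conditions can force a large random tiling or vertex configuration to separate into frozen and disordered regions. The first example was the arctic circle of domino tilings \cite{JPS}. It is now understood through a variational principle \cite{CKP}: the rescaled height function converges to a \emph{limit shape}, which minimizes the integral of a convex surface tension, and the \emph{arctic curve} is the boundary of its frozen parts. The basic example beyond dimers is the six-vertex model with domain wall boundary conditions, whose configurations are the alternating sign matrices. Its weights $a,b,c$ determine the parameter $\Delta=(a^2+b^2-c^2)/(2ab)$, and domino tilings correspond to $\Delta=0$.

The arctic curve of this model was predicted in \cite{CP,CPZ}, and recovered by Colomo and Sportiello \cite{CS} as an envelope of straight lines by their tangent method. Aggarwal \cite{Ag} proved the prediction for $a=b=c$, and other weights are treated in \cite{T1,T2}. Bufetov and Obukhov \cite{BO} have computed the whole limit shape for $a=b=c$, and Bufetov \cite{Bu} has announced it for $\Delta<-1$ and $-1<\Delta\le1/2$. These results rest on the exact solvability of the model.
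\medskip

The same questions arise when configurations receive an extra weight $q^{\rm volume}$ with $q^n$ fixed, which amounts to a constraint on the volume under the surface. This model was put forward by Palamarchuk and Reshetikhin \cite[Sections 2.4 and 3.2]{PR}, who expected it to have a limit shape. For dimers, the theory of Kenyon and Okounkov \cite{KO} applies. Di Francesco and Guitter \cite{DFG,DFG2} showed that the tangent method also extends to $q$-weighted free fermion models, the straight lines being replaced by curved geodesics. For $\Delta\neq0$, however, no exact solution with a volume weight is known. Lammers and Tassy \cite{LT} proved a variational principle for all weights, and strict convexity of the surface tension, hence uniqueness of the minimizer, in the monotone regime $c\ge\max(a,b)$. We know of no earlier description of the minimizer or of its frozen regions for $q\ne1$ and $\Delta\neq0$.
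\medskip

We treat this problem for all positive weights. A configuration is a function $W$ on $\{0,\dots,n\}^2$ whose increments in each variable are $0$ or $1$, with $W(i,0)=W(0,j)=0$, $W(i,n)=i$ and $W(n,j)=j$. It is the array of corner sums of an alternating sign matrix. A unit cell has weight $a$ if it is crossed by zero or two level lines of $W$, weight $b$ if a single line goes straight through it, and weight $c$ if a single line turns in it. The probability of $W$ is proportional to the product of the cell weights times
\[
q^{\sum_{i,j}W(i,j)},\qquad q=\ee^{-4\la/n},\qquad \la\neq0 .
\]
The rescaled height function on $\Omega=[-1,1]^2$ interpolates the values
\[
h_n(x)=x_1+x_2-1+\tfrac4n\,W(i,j),\qquad x=(x_1,x_2)=\big(1-\tfrac{2i}n,\,1-\tfrac{2j}n\big).
\]
Slopes $p=(s,t)$ range over a second square $N=[-1,1]^2$. A Lipschitz function $h$ on $\Omega$ is \emph{admissible} if $\nabla h\in N$ almost everywhere and $h=x_1x_2$ on $\partial\Omega$. Admissible functions lie between $h_{\min}=|x_1+x_2|-1$ and $h_{\max}=1-|x_1-x_2|$.

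Our first result holds for any surface tension. For a convex function $f$, we write $Mf$ for its Monge--Amp\`ere measure: $Mf(E)$ is the area of the set $\partial f(E)$ of subgradients at points of $E$. For smooth $f$ it has density $\det\nabla^2f$.

\begin{thm}\label{thm:dual}
Let $\sigma$ be a continuous convex function on $N$ and let $\la\ne0$. There is a unique continuous convex function $\tau$ on $N$ such that
\begin{equation}\label{eq:MA}
M\tau=M\sigma\ \text{ in }\inte N,\qquad \tau=\sigma-\la\,st\ \text{ on }\partial N .
\end{equation}
The functional $\cE(h)=\int_\Omega(\sigma(\nabla h)+\la h)\,dx$ has a unique admissible minimizer, namely
\begin{equation}\label{eq:shape}
h(x)=\inf_\gamma\ \max_{p\in\gamma}\Big(x\cdot p-\frac{\sigma(p)-\tau(p)}{\la}\Big),
\end{equation}
where $\gamma$ runs over the continuous paths in $N$ from $(-1,-1)$ to $(1,1)$.
\end{thm}

Neither smoothness nor strict convexity of $\sigma$ is assumed. The closest antecedent is \cite[Section 5.3]{KO}, where volume-constrained dimer minimizers are built by adding the amoebas of two Harnack curves with facets of equal areas. The local identity behind \eqref{eq:shape} is an anisotropic form of Bonnet's relation between constant mean curvature and constant Gauss curvature. For $\la=0$, the description of limit shapes by their tangent planes is due to Kenyon and Prause \cite{KP}, and it is used in \cite{Bu}.

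Now let $\sigma$ be the surface tension of the six-vertex model and let $h$ be given by \eqref{eq:shape}. The \emph{temperate region} is $T=\{h_{\min}<h<h_{\max}\}$, and the arctic curve is $\partial T$. The \emph{frozen region} at the corner $(1,1)$ is $F=\{h=x_1+x_2-1\}$, and the other three are defined in the same way. Set
\begin{equation}\label{eq:Lambda}
\Lambda(\theta)=\log\frac{b\cosh\theta+\sqrt{b^2\sinh^2\theta+c^2}}{a}.
\end{equation}

\begin{thm}\label{thm:six}
For all $a,b,c>0$ and $\la\neq0$, we have $\|h_n-h\|_\infty\to0$ in probability. Moreover:
\begin{enumerate}
\item[(i)] $h=h_{\min}$ if and only if $a\ge b+c$ and $q^n\le(\Delta+\sqrt{\Delta^2-1})^2$. Likewise, $h=h_{\max}$ if and only if $b\ge a+c$ and $q^{-n}\le(\Delta+\sqrt{\Delta^2-1})^2$.
\item[(ii)] In all other cases, and in particular for $\Delta<1$, the region $T$ is non-empty and convex. Its closure meets the four sides of $\Omega$ and contains none of its corners.
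\item[(iii)] Inside the open square, $F$ is a union of regions cut off by translates of the curve $\la(x_1+x_2)=\max\big(0,\Lambda(\la(x_1-x_2))\big)$. The translates are specified in \eqref{eq:union}.
\end{enumerate}
\end{thm}

A limit shape does not exclude a small density of defects in $F$. The last result shows that the arctic curve is the boundary of the exactly frozen regions.

\begin{thm}\label{thm:lattice}
Let $\Delta\le1$ and $\la\ne0$. The rescaled set $\{W=0\}$ converges in probability to $F$ in the Hausdorff distance. The corresponding statement holds at the other three corners.
\end{thm}

Section~\ref{sec:model} recalls the variational principle and obtains the few properties of the surface tension that we need. Section~\ref{sec:shape} proves Theorem~\ref{thm:dual}, first for a dense class of smooth surface tensions and then in general. Section~\ref{sec:arctic} reads the arctic curve off the behavior of $\tau$ at the vertices of $N$ and proves Theorem~\ref{thm:six}. Theorem~\ref{thm:lattice} is proved in Section~\ref{sec:lattice}. Section~\ref{sec:examples} gives explicit formulas for a strong volume weight and for $\Delta=0$, and Section~\ref{sec:conclusion} lists what remains open.

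\section{Surface tension and path weights}\label{sec:model}

\subsection{Variational principle}
We use the large deviation principle of \cite[Theorem 4.10]{LT}, which requires no monotonicity. It provides a continuous convex function $\sigma$ on $N$, depending only on $a,b,c$, with two properties.
\begin{enumerate}
\item[(V1)] Let $p\in\inte N$. The partition function at $q=1$ of an $l\times l$ square, whose boundary heights come from a height function within $O(1)$ of a plane of slope $p$, is $\exp(-l^2\sigma(p)+o(l^2))$.
\item[(V2)] At $q=1$, the functions $h_n$ satisfy a large deviation principle in the uniform norm, with speed $n^2/4$ and rate $\int_\Omega\sigma(\nabla h)$, minus its minimum, on admissible functions.
\end{enumerate}
The non-tautness hypothesis of \cite{LT} holds because the gradient of $x_1x_2$ lies in $\inte N$ inside $\Omega$. The volume weight is proportional to $\exp(-\frac{n^2}4\la\int h_n+O(n))$. By Varadhan's lemma, $h_n$ concentrates near the set of minimizers of $\cE$. The convergence in Theorem~\ref{thm:six} therefore follows from Theorem~\ref{thm:dual}.

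The model is invariant under $h(x)\mapsto h(-x)$ and $h(x)\mapsto h(x_2,x_1)$, so $\sigma(s,t)=\sigma(-s,-t)=\sigma(t,s)$. The reflection $h(x)\mapsto-h(-x_1,x_2)$ exchanges $a$ and $b$, and changes the signs of $\la$ and of $t$. It is thus enough to study one corner. We write $v=(1,1)$ for the slope of $h$ on $F$.

\subsection{Path formulation}\label{sec:paths}
We call $r=i-j$ the time and $z=i+j$ the altitude. The $k$-th level line separates $\{W<k\}$ from $\{W\ge k\}$. It visits one cell at each time $|r|\le n-k$, with center $(r,Z_k(r))$, and makes steps $e=\pm1$ in altitude. The paths satisfy $Z_1\le Z_2\le\cdots$, and two of them may share a cell but not a step. Up to a constant, $\sum W=-\frac12\sum_{k,r}Z_k(r)$.

Let $B_{ee'}$ be $b/a$ if $e=e'$ and $c/a$ otherwise. The $2\times2$ matrix $(B_{ee'}\exp(e'\theta))$ has Perron eigenvalue $\exp\Lambda(\theta)$. Let $\phi_\pm(\theta)$ be a positive right eigenvector, smooth in $\theta$. Given real sequences $\theta_r$ and $\mu_r$, we assign to a cell at time $r$ the modified weight
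\begin{equation}\label{eq:omega}
\omega=\frac{\text{cell weight}}{a}\ \cdot\ 
\frac{\prod_{\text{outgoing steps }e}\exp(e\theta_r-\mu_r)\,\phi_e(\theta_r)}{\prod_{\text{incoming steps }e}\phi_e(\theta_r)} .
\end{equation}
This kind of normalization is familiar from the stochastic six-vertex model \cite{GS}. For given incoming steps, the sum of $\omega$ over the outgoing steps is $1$, $\exp(\Lambda(\theta_r)-\mu_r)$ or $\exp(-2\mu_r)$, according as there are zero, one or two paths. We draw two consequences.
\begin{enumerate}
\item[(P1)] Suppose $\mu_r\ge\max(0,\Lambda(\theta_r))$. For any finite set of cells, and any prescribed steps entering it, the total $\omega$-weight of the configurations is at most $1$. To see this, sum over the outgoing steps of each cell, latest cells first.
\item[(P2)] Suppose $\theta_r=\theta$ and $\mu_r=\Lambda(\theta)$. The steps of an isolated path then form a two-state Markov chain of mean $\Lambda'(\theta)\in(-1,1)$. By the local limit theorem, the $m$-step paths with a given displacement $m\Lambda'(\theta)+O(1)$, of the right parity, have total weight at least $1/m$ for large $m$. This is uniform for bounded $\theta$. It remains true if $\theta_r=\theta+O(1/m)$ and $\mu_r=\Lambda(\theta_r)$, since the weights change by a bounded factor.
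\end{enumerate}

\subsection{The surface tension near a vertex}
The following description of the frozen phase is classical in the Bethe ansatz literature, see \cite[Section 4]{PR}. We include a direct proof. Subdifferentials are taken relative to $N$.

\begin{lem}\label{lem:sigma}
We have $\sigma(v)=-\log a$ and
\begin{equation}\label{eq:B}
\cB:=\partial\sigma(v)=\big\{X\in\R^2:\ X_1+X_2\ge\max(0,\Lambda(X_1-X_2))\big\}.
\end{equation}
The function $\sigma$ is affine on each edge of $N$, and $M\sigma(\inte N)<\infty$. On $Q=(-\infty,0]^2$, the directional derivative $S(d)=\sigma'(v;d)$ is continuous and equals $\sup_{X\in\cB}X\cdot d$.
\end{lem}

\begin{proof}
At slope $p$, the numbers of down and up steps per cell are $(1-s)/2$ and $(1-t)/2$. For $\theta_r=X_1-X_2$ and $\mu_r=X_1+X_2$, the total $\omega$-weight of the square in (V1) is therefore
\begin{equation}\label{eq:box}
\exp\big(l^2\,[-\sigma(p)-\log a+X\cdot(p-v)]+o(l^2)\big).
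\end{equation}
If $X$ belongs to the set on the right of \eqref{eq:B}, then (P1) gives $\sigma(p)\ge-\log a+X\cdot(p-v)$.

Conversely, fix $\theta$, and put $y=\Lambda'(\theta)$ and $X^\theta=\frac12(\Lambda(\theta)+\theta,\Lambda(\theta)-\theta)$. Consider paths pinned every $m$ steps at lattice points nearest to the lines $z=yr+10mk$, $k\in\mathbb Z$. They never meet, and they produce the slope $p_m=v-(1-y,1+y)/(5m)$. By (P2) and \eqref{eq:box},
\[
\sigma(p_m)\le-\log a+X^\theta\cdot(p_m-v)+O(m^{-2}\log m).
\]
Hence $\sigma(v)=-\log a$, and every $X\in\partial\sigma(v)$ satisfies $(X-X^\theta)\cdot(1-y,1+y)\ge0$. The choice $\theta=X_1-X_2$ gives $X_1+X_2\ge\Lambda(X_1-X_2)$. Also $X_1+X_2\ge0$, since $\sigma(-v)=\sigma(v)$. This proves \eqref{eq:B}.

The difference $\Lambda(\theta)-|\theta|-\log(b/a)$ is positive and $O(\ee^{-2|\theta|})$. Thus $\inf_{\cB}X_1=\frac12\log(b/a)$, and $\sigma(s,1)\ge-\log a+\frac{1-s}2\log(a/b)$. Equality holds at $s=\pm1$, because $\sigma(-1,1)=-\log b$ by reflection. By convexity it holds on the whole edge.

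The same estimate shows that the complement of the subdifferentials at the four vertices consists of a bounded set and four exponentially thin tentacles. It has finite area, so $M\sigma$ is finite. Finally, $S$ agrees with the support function of $\cB$ in $\inte Q$ by convexity, and on $\partial Q$ by the computation on the edges. This support function is finite, convex and lower semicontinuous on the polyhedral set $Q$, hence continuous.
\end{proof}

\section{Limit shape}\label{sec:shape}

In this section $\sigma$ is any continuous convex function on $N$.

\subsection{The Monge--Amp\`ere problem}\label{sec:MA}
We use the following facts about continuous convex functions on a compact convex subset of the plane. For (M3) see \cite{Ha}, and for the others see \cite[Chapters 2 and 3]{Fi}.
\begin{enumerate}
\item[(M1)] If $Mf\le Mg$ on an open set $O$ and $f\ge g$ on $\partial O$, then $f\ge g$ on $O$.
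\item[(M2)] We have $M(f+g)\ge Mf$. Locally uniform convergence of functions implies vague convergence of their Monge--Amp\`ere measures.
\item[(M3)] The Dirichlet problem for a finite measure is solvable whenever the boundary values are those of some continuous convex function.
\item[(M4)] If $Mf$ has a smooth positive density in the interior, then $f$ is smooth there. This is special to dimension two.
\end{enumerate}

The convex function $u_-=|s+t|-1$ and the concave function $u_+=1-|s-t|$ both equal $st$ on $\partial N$. Suppose $\la>0$. Then $\sigma-\la u_+$ is convex, has the boundary values required in \eqref{eq:MA}, and has Monge--Amp\`ere measure at least $M\sigma$. Using (M3), solve the Dirichlet problem for the restrictions of $M\sigma$ to compact sets increasing to $\inte N$. By (M1), the solutions decrease and stay above $\sigma-\la u_+$. Their limit $\tau$ is thus continuous on $N$ and solves \eqref{eq:MA}. It is unique by (M1), which also gives $\tau+\la u_-\le\sigma$. For $\la<0$ we exchange $u_+$ and $u_-$. In both cases
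\begin{equation}\label{eq:u}
u:=\frac{\sigma-\tau}{\la}\qquad\text{satisfies}\qquad u_-\le u\le u_+ .
\end{equation}
The function $u$ depends continuously on $(\sigma,\la)$, for $\la\ne0$ and the uniform norms. Indeed, along a convergent sequence of data, the convex functions $\tau$ have locally uniform subsequential limits. The convergence is uniform by \eqref{eq:u}, and the limit is identified by (M2) and uniqueness.

Write $f_x(p)=x\cdot p-u(p)$ and define $h(x)=\inf_\gamma\max_\gamma f_x$, as in \eqref{eq:shape}. The map $u\mapsto h$ is $1$-Lipschitz for the uniform norms, and $h$ is $1$-Lipschitz in each variable. For $x_1=1$ we have $f_x=x_2+(s-x_2)(1-t)$ on $\partial N$. Then $h(x)\ge f_x(v)=x_2$, and the path along the edges $s=-1$ and $t=1$ gives equality. The other sides are similar, so $h$ is admissible.

The next lemma is a version of Rad\'o's classical argument on nodal lines; see also \cite{Al}.

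\begin{lem}\label{lem:nodal}
Let $f$ be the difference of an affine function and $u$.
\begin{enumerate}
\item[(a)] Each connected component of $\{p\in N: f(p)\neq0\}$ contains a vertex of $N$.
\item[(b)] Let $f(p_0)=0$, and consider disjoint arcs issuing from $p_0$ on which the sign of $f$ alternates, cyclically if $p_0\in\inte N$. These arcs lie in distinct components.
\end{enumerate}
\end{lem}

\begin{proof}
A component which misses $\partial N$ is an open set on whose boundary $f$ vanishes. Since $M\sigma=M\tau$, (M1) gives $f=0$ in it, which is absurd. So every component meets an edge. As $f$ is affine on that edge, the component contains one of its ends.

If two of the arcs lay in one component, they could be joined into a Jordan curve through $p_0$ on which $f$ has constant sign away from $p_0$. The inside of this curve misses $\partial N$. It contains an arc of the opposite sign, hence the whole component of that arc. This contradicts (a).
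\end{proof}

\subsection{Smooth surface tensions}
We first prove that $h$ is a minimizer when
\begin{equation}\label{eq:class}
\sigma=\sigma_0-\eps\sqrt{1-s^2}-\eps\sqrt{1-t^2},
\end{equation}
with $\eps>0$ and $\sigma_0$ smooth and convex near $N$. The square roots serve to suppress frozen regions. By (M4), $\tau$ is smooth in $\inte N$. The equation $\det\nabla^2\sigma=\det\nabla^2\tau$ can be written
\[
\operatorname{tr}\big(\operatorname{cof}(\nabla^2\sigma+\nabla^2\tau)\,\nabla^2u\big)=0 ,
\]
which is a linear elliptic equation for $u$ with smooth coefficients.
\medskip

\noindent\emph{Step 1: $\nabla u$ is an injective local diffeomorphism from $\inte N$ into $\inte\Omega$.}
Let $p_0\in\inte N$, $x=\nabla u(p_0)$ and $f=f_x-f_x(p_0)$. This is a non-constant solution of the elliptic equation, with a critical zero at $p_0$. By the Hartman--Wintner theorem \cite{HW}, its leading term at $p_0$ is, in suitable linear coordinates, a non-zero homogeneous harmonic polynomial of some degree $k\ge2$. Its zero set cuts a neighborhood of $p_0$ into $2k$ sectors of alternating signs.

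By Lemma~\ref{lem:nodal}, we have $2k\le4$. So $k=2$ and $\det\nabla^2u(p_0)<0$, and each of the four sectors is connected in $\{f\ne0\}$ to its own vertex. Adjacent vertices of equal sign would be joined by an edge, so the signs alternate around $\partial N$. The values of $f_x$ add up to $-2$ at $\pm(1,1)$ and to $2$ at $\pm(1,-1)$. The negative vertices are therefore $\pm(1,1)$, and comparing adjacent vertices gives $|x_1|,|x_2|<1$.

We obtain a path from $-v$ to $v$ in $\{f<0\}\cup\{p_0\}$, and a path between the other two vertices in $\{f>0\}\cup\{p_0\}$. The latter meets every $\gamma$, so that
\begin{equation}\label{eq:legendre}
h(x)=x\cdot p_0-u(p_0)\qquad\text{for }x=\nabla u(p_0).
\end{equation}
If also $\nabla u(p_1)=x$, then $f(p_1)=0$ by \eqref{eq:legendre}. The negative path through $p_1$ must meet the positive path through $p_0$, which forces $p_1=p_0$.
\medskip

\noindent\emph{Step 2: behavior at the vertices.}
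Fix a vertex, and let $\xi,\eta$ be the distances to its two edges. We claim that, for small $\delta$,
\begin{equation}\label{eq:barrier}
|\la|\,|u-st|\le\psi:=A(\xi\eta)^{3/4}\quad\text{on }\{\xi,\eta\le\delta\},\qquad A=2|\la|\delta^{-1/2}.
\end{equation}
This holds on the boundary of the small square, since $|u-st|\le u_+-u_-=2\min(\xi,\eta)$. Inside, put $J=\operatorname{diag}(\xi^{3/4},\eta^{3/4})$ and $\varrho=A(\xi^{1/4}\eta^{3/4}+\xi^{3/4}\eta^{1/4})$, so that $2A\sqrt{\xi\eta}\le\varrho\le4|\la|\sqrt\delta$. As $\delta\to0$, we have $J\nabla^2\sigma J=2^{-3/2}\eps I+o(1)$ uniformly. The matrix $J\nabla^2(-\la st\pm\psi)J$ has trace $\mp\frac3{16}\varrho$ and norm $O(\varrho)$. The functions $g_\pm=\sigma-\la st\pm\psi$ are therefore convex on the small square, and
\[
(\det J)^2\big(\det\nabla^2g_\pm-\det\nabla^2\sigma\big)=\big(\mp\tfrac3{16}2^{-3/2}\eps+o(1)\big)\varrho .
\]
Thus $Mg_+\le M\tau\le Mg_-$. By (M1), $g_-\le\tau\le g_+$, which is \eqref{eq:barrier}.

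So $u$ agrees with $st$ to first order at each vertex. For $x\in\inte\Omega$, it follows that $f_x$ has strict local minima at $\pm(1,1)$ and strict local maxima at $\pm(1,-1)$. Every $\gamma$ must leave a neighborhood of each minimum, so $h(x)>f_x(\pm(1,1))$. A path which follows $\partial N$, but cuts the corner at one of the maxima, shows that $h(x)<f_x(\pm(1,-1))$.
\medskip

\noindent\emph{Step 3: $\nabla u$ maps onto $\inte\Omega$.}
The image is open, so it suffices to show that it is closed in $\inte\Omega$. Suppose that $\nabla u(p_k)\to x\in\inte\Omega$ and $p_k\to p\in\partial N$. By \eqref{eq:legendre} we have $h(x)=f_x(p)$, so $p$ is not a vertex, by Step 2. Suppose $p$ lies on the open edge $t=1$. The convex functions $\sigma(\cdot,t)$ and $\tau(\cdot,t)$ converge as $t\to1$ to functions which are differentiable on $(-1,1)$, so their derivatives converge locally uniformly. Hence $\partial_su(p_k)\to1$, contrary to $x_1<1$. The other edges are excluded in the same way.
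\medskip

\noindent\emph{Step 4: minimality.}
By \eqref{eq:legendre}, $h$ is smooth in $\inte\Omega$, with $\nabla h=(\nabla u)^{-1}$ and $\nabla^2h=(\nabla^2u)^{-1}$. Expand the identity $\det(\nabla^2\sigma-\la\nabla^2u)=\det\nabla^2\sigma$ and divide by $\la\det\nabla^2u$. The result is $\operatorname{tr}(\nabla^2\sigma\,\nabla^2h)=\la$, which is the Euler--Lagrange equation
\[
\operatorname{div}\big(\nabla\sigma(\nabla h)\big)=\la .
\]
For admissible $g$, the function $g_\delta=h+(g-h-\delta)_+-(h-g-\delta)_+$ is admissible and equals $h$ near $\partial\Omega$. Convexity of $\sigma$ and an integration by parts give $\cE(g_\delta)\ge\cE(h)$. Letting $\delta\to0$, we get $\cE(g)\ge\cE(h)$ by dominated convergence.

\subsection{Arbitrary surface tensions}
By dilation and mollification, any continuous convex $\sigma$ is a uniform limit of functions of the form \eqref{eq:class}. By Section~\ref{sec:MA}, the corresponding functions $u$ and $h$ converge uniformly. The functionals converge uniformly on admissible functions, and $\cE$ is lower semicontinuous by convexity. Therefore \eqref{eq:shape} is a minimizer in general. Step 1 also shows, in the limit, that $u$ is $1$-Lipschitz in each variable.

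To prove uniqueness, we display the dependence on $\la$. Let $g$ be any minimizer of $\cE_\la$, and let $\la'>\la$ be non-zero. Add the inequalities
\[
\cE_\la(g)\le\cE_\la(\max(g,h_{\la'})),\qquad \cE_{\la'}(h_{\la'})\le\cE_{\la'}(\min(g,h_{\la'})).
\]
The terms containing $\sigma$ cancel, leaving $(\la'-\la)\int(h_{\la'}-g)_+\le0$. So $g\ge h_{\la'}$, and similarly $g\le h_{\la''}$ for non-zero $\la''<\la$. Since \eqref{eq:shape} is continuous in $\la$, we conclude that $g=h_\la$. Theorem~\ref{thm:dual} is proved.

\section{Arctic curve}\label{sec:arctic}

From now on $\sigma$ is the surface tension of the six-vertex model.

\subsection{The frozen region and its tangent curves}\label{sec:frozen}
Since $u$ is Lipschitz and $\tau=\sigma-\la u$ is convex, Lemma~\ref{lem:sigma} shows that $\tilde S(d)=\tau'(v;d)$ is finite and continuous on $Q$. It is the support function of $\tilde\cB:=\partial\tau(v)$. The difference quotients of $u$ at $v$ converge, uniformly in the direction, to $u'(v;d)=(S(d)-\tilde S(d))/\la$. We claim that, for $x\in\inte\Omega$,
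\begin{equation}\label{eq:criterion}
x\in F\quad\Longleftrightarrow\quad x\cdot d\le\frac{S(d)-\tilde S(d)}{\la}\ \text{ for some }d\in Q\setminus\{0\}.
\end{equation}
Note that $x\in F$ means $h(x)=f_x(v)$. If there is no such $d$, then $v$ is a strict local minimum of $f_x$, and $h(x)>f_x(v)$. If the inequality is strict for some $d$, then $f_x<f_x(v)$ on a short open segment issuing from $v$. By Lemma~\ref{lem:nodal}(a), this segment is connected in $\{f_x<f_x(v)\}$ to a vertex. This vertex is $-v$, because $f_x>f_x(v)$ at the two neighbors of $v$. Hence $h(x)=f_x(v)$. In the case of equality, we apply this to $x+\eps v$ and use that $F$ is closed.

By \eqref{eq:criterion}, the set $\inte\Omega\setminus F$ is an intersection of half-planes. The same holds at the other corners, so $T$ is convex.

The criterion has a geometric form. Within $\inte\Omega$,
\begin{equation}\label{eq:union}
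F=\bigcup_{X'\notin\inte\tilde\cB}\{x:\la x+X'\in\cB\}\quad(\la>0),\qquad
F=\bigcup_{X'\in\tilde\cB}\{x:\la x+X'\notin\inte\cB\}\quad(\la<0).
\end{equation}
Indeed, a point outside $\inte\cB$ satisfies $X\cdot d\ge S(d)$ for some $d\in Q\setminus\{0\}$, and likewise for $\tilde\cB$. This shows that both unions lie in $F$. Conversely, let $d$ be as in \eqref{eq:criterion}. On $\partial Q$ we have $u'(v;d)=v\cdot d<x\cdot d$, so $d\in\inte Q$, and the suprema defining $S(d)$ and $\tilde S(d)$ are attained. For $\la>0$, take $X'=X-\la x$, where $X\in\cB$ attains $S(d)$. For $\la<0$, take $X'\in\tilde\cB$ attaining $\tilde S(d)$.

Together with \eqref{eq:B}, this proves Theorem~\ref{thm:six}(iii). For $a\le b+c$, the translates of $\la^{-1}\partial\cB$ are the typical trajectories of a single $q$-weighted path. Thus \eqref{eq:union} establishes for interacting paths the envelope picture used in \cite{DFG} for free fermions.

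We shall also need the function $w=u-(s+t-1)$. It is non-negative by \eqref{eq:u}, and it vanishes on the two edges at $v$. Its derivative $\kappa(d)=u'(v;d)-v\cdot d$ is non-negative, and we claim that it is \emph{concave}. Otherwise, there would be a linear function $L$ and three successive directions along which $w(p)-L(p-v)$ has signs $+,-,+$ near $v$. By Lemma~\ref{lem:nodal}, the two positive rays lie in distinct components and are connected to vertices other than $v$. These vertices cannot be adjacent, so they are the two neighbors of $v$, where $w=0$. Then $L<0$ on $Q\setminus\{0\}$, and the middle sign contradicts $w\geq0$.

\subsection{Existence of the frozen corners}
If $\kappa\not\equiv0$, then \eqref{eq:criterion} shows that $F$ contains a neighborhood in $\Omega$ of the corner $(1,1)$. If $\kappa\equiv0$, then $F$ misses $\inte\Omega$. The next lemma shows that the second case is rigid. It replaces a Hopf lemma, for which we lack the regularity.

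\begin{lem}\label{lem:rigid}
The conditions $\kappa\equiv0$, $u=u_-$ and $h=h_{\max}$ are equivalent.
\end{lem}

\begin{proof}
Every $\gamma$ meets the diagonal $s+t=0$. If $u=u_-$, then $f_x\ge1-|x_1-x_2|$ there, so $h=h_{\max}$. If $h=h_{\max}$, then $F$ misses $\inte\Omega$, so $\kappa\equiv0$.

Now assume $\kappa\equiv0$. Subtract an affine function from $\sigma$ to get a function $f_0$ which vanishes on the two edges at $v$. The convex function $f_1=f_0-\la w$ also vanishes there. We have $Mf_0=Mf_1$ and $\partial f_0(v)=\partial f_1(v)$.

On the triangle $s+t\ge0$, use the coordinates $\alpha=2-s-t\in[0,2]$ and $\beta=t-s\in[-\alpha,\alpha]$, and compute subgradients $(R,Y)$ and areas in these coordinates. For $f=f_0$ or $f_1$, put
\[
\Phi_f(\alpha,Y)=\min_{|\beta|\le\alpha}\big(f(\alpha,\beta)-Y\beta\big).
\]
This function is continuous, convex in $\alpha$, and zero at $\alpha=0$. The pair $(R,Y)$ is a subgradient of $f$ at some point with first coordinate $\alpha$ exactly when $R\in\partial_\alpha\Phi_f(\alpha,Y)$. Subgradients at points of the two open edges satisfy $R\pm Y=0$ and carry no area. Hence
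\[
Mf(\{\alpha<\alpha_0\})=\int_\R\big(\partial^-_\alpha\Phi_f(\alpha_0,Y)-\partial^+_\alpha\Phi_f(0,Y)\big)\,dY .
\]
Integration over $\alpha_0\in(0,2)$ gives
\[
\int(2-\alpha)_+\,dMf=\int_\R\big(\Phi_f(2,Y)-2\,\partial^+_\alpha\Phi_f(0,Y)\big)\,dY .
\]
The left side is finite by Lemma~\ref{lem:sigma}, and is the same for $f_0$ and $f_1$. So is the quantity $\partial^+_\alpha\Phi_f(0,Y)=\sup\{R:(R,Y)\in\partial f(v)\}$. Therefore $\Phi_{f_0}(2,\cdot)-\Phi_{f_1}(2,\cdot)$ has integral zero. It has constant sign, since $w\ge0$, and so it vanishes. By Legendre duality, $w=0$ on the diagonal $s+t=0$. Thus $u=u_-$ on the boundary of each of the two triangles where $u_-$ is affine, and (M1) gives $u=u_-$.
\end{proof}

By reflection, the corners $\pm(1,-1)$ are frozen unless $u=u_+$, which is equivalent to $h=h_{\min}$. Suppose now that $h$ is neither $h_{\min}$ nor $h_{\max}$. Then all four corners have frozen neighborhoods. The closed sets $\{h=h_{\min}\}$ and $\{h=h_{\max}\}$ are disjoint in $\inte\Omega$. An open segment which crosses $\Omega$ close and parallel to a side meets both of them, so it also meets $T$. This proves Theorem~\ref{thm:six}(ii).

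\subsection{The melting transition}
It remains to decide when $u=u_+$. Let $I$ be the open diagonal $s=t$. We claim that $u=u_+$ if and only if
\begin{equation}\label{eq:extremal}
\sigma\text{ is affine on }I\qquad\text{and}\qquad\sigma+\la|s-t|\text{ is convex on }N.
\end{equation}
If \eqref{eq:extremal} holds, the measures $M\sigma$ and $M(\sigma-\la u_+)$ agree off $I$. Both vanish on $I$, where all subgradients lie on one line. So $\tau=\sigma-\la u_+$.

Conversely, let $u=u_+$. The second condition holds because $\tau$ is convex. Up to a constant, one of $\sigma,\tau$ is obtained from the other by adding $|\la||s-t|$. Slice $\partial\sigma(I)$ and $\partial\tau(I)$ according to the component of the subgradient along $I$. The slices are intervals, and the addition lengthens each non-empty one by a fixed positive amount. The two sets have the same finite area, so the range of this component has length zero. This means that $\sigma$ is affine on $I$.

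Put $\la_-=\max(-\la,0)$. Then \eqref{eq:extremal} is equivalent to
\begin{equation}\label{eq:kink}
\sigma(s,t)\ge-\log a+\la_-|s-t|\qquad\text{on }N.
\end{equation}
Indeed, under \eqref{eq:extremal}, both $\sigma$ and $\sigma+\la|s-t|$ are convex, symmetric in $s,t$, and equal to $-\log a$ on $I$. So both are at least $-\log a$. In the other direction, \eqref{eq:kink} and convexity force $\sigma=-\log a$ on $I$. The function $\sigma+\la|s-t|$ is then convex on each side of $I$ and minimal on $I$, hence convex.

By symmetry, \eqref{eq:kink} says that $(\la_-,-\la_-)\in\cB$, that is, $\Lambda(2\la_-)\le0$. By \eqref{eq:Lambda}, this holds exactly when $a>b$ and $\cosh(2\la_-)\le\Delta$. Since $q^n=\ee^{-4\la}$, we obtain the first half of Theorem~\ref{thm:six}(i). The second half follows by reflection, and Theorem~\ref{thm:six} is proved.

\section{Freezing at the lattice scale}\label{sec:lattice}

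We now assume $\Delta\le1$. Then $a\le b+c$, so that $\Lambda\ge0$. The hypothesis is symmetric in $a$ and $b$, so one corner again suffices.

\subsection{Reduction to a halving estimate}
Use the rescaled time $\rho=r/n=(x_2-x_1)/2$ and altitude $\zeta=z/n=1-(x_1+x_2)/2$. For either sign of $\la$, each region in \eqref{eq:union} has the form $\{\zeta\le g(\rho)\}$, with
\begin{equation}\label{eq:geodesic}
g(\rho)=\zeta_*-\frac{\Lambda(\theta_*-2\la\rho)}{2\la}.
\end{equation}
Since $F\subset\{\zeta\le1\}$, we have $g\le1$ on $[-1,1]$. Fix such a curve, and note that $y_*:=\max_{[-1,1]}|g'|<1$. A \emph{ceiling} is a function $G(r)=ng(r/n)-\text{const}$, with a positive constant. Let $\mathsf A(K,G)$ be the event that at most $K$ paths visit a cell whose center satisfies $z\le G(r)$. Below, $C$ denotes large constants which depend only on $a,b,c,\la,\theta_*$.

\begin{lem}\label{lem:halving}
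There is $\eps_0>0$ such that the following holds for large $n$. Let $K=\eps n\ge1$ be an integer with $\eps\le\eps_0$, and put $\delta=\eps^{1/7}$. For every ceiling $G$,
\[
\mathbb P\big(\mathsf A(K,G)\setminus\mathsf A(\lfloor K/2\rfloor,G-2\delta n)\big)\le\exp(-n^{5/7}/C).
\]
\end{lem}

Theorem~\ref{thm:lattice} follows. Fix $\eps_1\le\eps_0$. By Theorem~\ref{thm:six}, the event $\mathsf A(\lfloor\eps_1n\rfloor,ng(\cdot/n)-1)$ has probability tending to $1$. Apply the lemma $O(\log n)$ times, until $K=0$. The ceiling is lowered in total by at most $C\eps_1^{1/7}n$. As $\eps_1$ is arbitrary, $W$ vanishes with high probability near any given point with $\zeta<g(\rho)$.

By \eqref{eq:union}, such points, for the various curves $g$, accumulate at every point of $F\cap\inte\Omega$. The set $F$ contains the rectangle between any of its points and the corner $(1,1)$. So each point of $F$ is either a limit of points of $F\cap\inte\Omega$, or lies on one of the sides $i=0$, $j=0$, where $W=0$. By compactness, all of $F$ is close to $\{W=0\}$ with high probability. On compact sets disjoint from $F$, we have $W>0$ with high probability by Theorem~\ref{thm:six}.

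\subsection{Conditioning}
We turn to the proof of Lemma~\ref{lem:halving}. On $\mathsf A(K,G)$, the paths make at most $2Kn$ visits to cells below $G$. So among the ceilings $G'=G-2l$, with $1\le l\le\delta n/2$, there is one for which
\[
\nu:=\#\{(k,r):\ G'(r)<Z_k(r)\le G'(r)+2\}\le5K/\delta .
\]
If $\mathsf A(\lfloor K/2\rfloor,G-2\delta n)$ fails, then at some time $r_0$ at least $K/2$ paths lie at depth at least $\delta n$ below $G'$. We fix $G'$ and $r_0$, at the cost of a factor $2n^2$ in probability. We call this last event \emph{bad}, and write $G$ for $G'$ from now on.

Let $\cD$ be the set of cells with $z\le G(r)$. Condition on all the steps which do not join two cells of $\cD$. This fixes $W$ outside the set $D$ of sites surrounded by four cells of $\cD$. It also fixes $\nu$, and the times at which each path is in $\cD$. We may assume that only the first $K$ paths can visit $\cD$, and that $\nu\le5K/\delta$. At most $2\nu$ steps enter or leave $\cD$.

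Use the weights \eqref{eq:omega} with $\theta_r=\theta_*-2\la r/n$ and $\mu_r=\Lambda(\theta_r)$. Summation by parts gives $\sum_{\rm steps}e\theta_r=\frac{2\la}n\sum_{k,r}Z_k(r)+\text{const}$, which is the logarithm of the volume weight. The factors $\exp(-\mu_r)$ contribute a constant. The two factors $\phi$ attached to a step inside $\cD$ cancel up to $1+O(1/n)$. Let $\mathcal Z$ be the total $\omega$-weight in $\cD$ of the configurations compatible with the conditioning, and $\mathcal Z_{\rm bad}$ that of the bad ones. The conditional probability of the bad event is then at most
\begin{equation}\label{eq:ratio}
\ee^{CK}\,\mathcal Z_{\rm bad}/\mathcal Z .
\end{equation}

\subsection{Upper bound}
Let $\omega'$ be the weights obtained by replacing $\theta_r$ by $\theta_r-\vartheta$ for $r<r_0$, also in $\mu_r$, where $0<\vartheta\le1$. A step $e$ leaving a cell of $\cD$ at a time $r<r_0$ contributes to $\log(\prod\omega'/\prod\omega)$ the amount
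\[
-\vartheta e+\Lambda(\theta_r)-\Lambda(\theta_r-\vartheta)\ \ge\ \vartheta\big(G(r+1)-G(r)-e\big)-C\vartheta^2-C/n,
\]
by \eqref{eq:geodesic}. The factors $\phi$ contribute $O(K+\nu)$ in all. The terms $G(r+1)-G(r)-e$ telescope along each stay of a path in $\cD$. Their sum is the total depth below $G$ of the paths in $\cD$ at time $r_0$, up to $O(\nu)$. For a bad configuration, therefore,
\[
\log\Big(\prod\omega'\Big/\prod\omega\Big)\ge\tfrac12\vartheta\delta Kn-C\vartheta^2Kn-CK/\delta .
\]
The total $\omega'$-weight is at most $1$ by (P1), since $\Lambda\ge0$. Take $\vartheta$ to be a small multiple of $\delta$. As $n\delta^3\ge n^{4/7}$, we obtain
\begin{equation}\label{eq:upper}
\mathcal Z_{\rm bad}\le\exp(-Kn\delta^2/C).
\end{equation}

\subsection{Lower bound}
We construct configurations in which the paths follow the ceiling at a distance from one another. Put $m=\lfloor\eps^{-1/2}\rfloor\le\sqrt n$, and cut time into blocks of $m$ steps. For $1\le k\le K$, let $Y_k$ be any path which, at each end of a block, passes through the highest cell center of the infinite lattice below $G-10m(K+1-k)$. It stays within $3m$ of this curve. The $Y_k$ are thus disjoint, and $W^Y(r,z)=\#\{k:Y_k(r)<z\}$ is a height function.

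Let $\partial D$ be the set of sites outside $D$ which are adjacent to $D$. A site of $\partial D$ either lies on a side $i=0$ or $j=0$, where $W=0$, or lies within distance $2$ of the ceiling, where $W\le K=W^Y$. The largest height function compatible with the conditioning is given on $D$ by
\begin{equation}\label{eq:Wplus}
W^+(i,j)=\min_{(i',j')\in\partial D}\big(W(i',j')+(i-i')_++(j-j')_+\big).
\end{equation}
Since $W^Y\ge W$ on $\partial D$, the function $\min(W^Y,W^+)$ on $D$ is also compatible with the conditioning. For $k\le K$, its $k$-th path is $\max(Y_k,Z_k^+)$, where $Z_k^+$ is the $k$-th path of $W^+$.

Call a block \emph{good for $k$} if the $k$-th path is in $\cD$ at all times within $C_1Km$ of the block, where $C_1=\lceil 20/(1-y_*)\rceil$. We claim that $Z_k^+<Y_k$ on such a block. Let $r$ be a time in the block, and consider the site with $z=Y_k(r)-1\ge G(r)-14Km$. Since $\cD$ has cells at the times $r\pm C_1Km$, we have $G(r)-|r|\ge20Km$. So the site lies in $D$, and $\min(i,j)\ge K$. We check that every term in \eqref{eq:Wplus} is at least $k$.
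\begin{itemize}
\item A site with $i'=0$ or $j'=0$ gives at least $\min(i,j)\ge K$.
\item Any other site of $\partial D$ with $|r'-r|\le C_1Km$ lies above the $k$-th path, so $W\ge k$ there.
\item Any remaining site gives at least $\frac12(z-z'+|r-r'|)\ge\frac12\big((1-y_*)C_1Km-16Km\big)\ge K$.
\end{itemize}
This proves the claim. On good blocks, the new $k$-th path is therefore $Y_k$.

Let each $Y_k$ vary on the blocks which are good for $k$, and fix it elsewhere. This produces distinct configurations. The number of visits to $\cD$ which are not strictly inside a good block is at most $C(Kn/m+\nu Km)$. Each cell so visited has weight at least $1/C$. Every other occupied cell carries a single path, and its weight is a transition probability of the chain in (P2). As $m^2\le n$, (P2) applies to each of the at most $CKn/m$ good blocks. Using $Km\le n\eps^{1/2}$, we find
\begin{equation}\label{eq:lower}
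\mathcal Z\ge\exp\Big(-CKn\frac{\log m}{m}-C\nu Km\Big)\ge\exp\big(-CKn\,\eps^{5/14}\big).
\end{equation}

Now $\delta^2=\eps^{4/14}$. If $\eps_0$ is small, \eqref{eq:upper} and \eqref{eq:lower} show that \eqref{eq:ratio} is at most $\exp(-Kn\delta^2/C)$. Since $Kn\delta^2\ge n^{5/7}$, this proves Lemma~\ref{lem:halving}, and with it Theorem~\ref{thm:lattice}.

\section{Examples}\label{sec:examples}

\subsection{Strong volume weight}
Let $\Delta<1$ and $\la>0$, and put $L=\log\frac{b+c}a>0$. We show that
\begin{equation}\label{eq:strip}
T\subset\{|x_1+x_2|<L/\la\},
\end{equation}
and that, as $\la\to\infty$, the arctic curve crosses the diagonal at $x_1=x_2=\pm L/(2\la)+O(\la^{-2})$. For $q$-weighted alternating sign matrices, $L=\log2$. The case $\la<0$ follows by reflection.

By \eqref{eq:B}, $S(-v)=-L$. Put $\tilde L=-\tilde S(-v)$. It is non-negative, because $\tau$ is convex and $\tau(-v)=\tau(v)$. Taking $d=-v$ in \eqref{eq:criterion}, and using central symmetry, gives \eqref{eq:strip}. Since $u'(v;\cdot)$ is concave and symmetric, a point of the open diagonal lies in $F$ exactly when $x_1+x_2\ge(L-\tilde L)/\la$.

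It remains to bound $\tilde L$. A subgradient of $\tau$ at $(1,-1)$ satisfies
\[
X_1-X_2\ge\tau(1,-1)-\tau(0,0)\ge\tau(1,-1)-\tau(v)=2\la+\log(a/b)=:H .
\]
So the rectangle $\{|X_1+X_2|<\tilde L,\ |X_1-X_2|<H\}$ contains no subgradient at a vertex. Every point of the plane is a subgradient somewhere in $N$, and the open edges contribute no area. Hence $2\tilde LH\le M\tau(\inte N)=M\sigma(\inte N)$, and $\tilde L=O(1/\la)$.

\subsection{The free fermion case}
As a check, let $a^2+b^2=c^2$. The model is then equivalent to weighted domino tilings of the Aztec diamond \cite{EKLP}, a case covered by the methods of \cite{KO,DFG2}. By \cite{KOS}, $M\sigma$ is a multiple of Lebesgue measure which does not depend on $a$ and $b$. By Lemma~\ref{lem:sigma}, the solution $\tau$ of \eqref{eq:MA} is therefore itself a free fermion surface tension, with weights
\[
\tilde a=a\,\ee^{\la},\qquad\tilde b=b\,\ee^{-\la},\qquad\tilde c=(\tilde a^2+\tilde b^2)^{1/2}.
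\]
By \eqref{eq:criterion} and the concavity of $u'(v;\cdot)$, the arc bounding $F$ consists of the points $(X-X')/\la$, where $X\in\partial\cB$ and $X'\in\partial\tilde\cB$ have parallel tangents. Writing the common value of $\Lambda'$ as $y/\sqrt{1+y^2}$, with $y\in\R$, we get
\begin{align*}
\la(x_1-x_2)&=\arcsinh\frac{cy}{b}-\arcsinh\frac{\tilde cy}{\tilde b},\\
\la(x_1+x_2)&=\arccosh\frac{c\sqrt{1+y^2}}{a}-\arccosh\frac{\tilde c\sqrt{1+y^2}}{\tilde a}.
\end{align*}
For $a=b$ and $\la\to0$, this becomes $(x_1-x_2,\,x_1+x_2)=\sqrt2\,(-y,\sqrt{1+y^2})/\sqrt{1+2y^2}$. This is a quarter of the arctic circle $x_1^2+x_2^2=1$ of \cite{JPS}.

\section{Conclusion and discussion}\label{sec:conclusion}

In slope space, a volume weight changes the boundary values of the surface tension and preserves its Monge--Amp\`ere measure. This turns a variational problem with a free boundary into the Dirichlet problem \eqref{eq:MA} on a fixed square. To describe the frozen regions, we needed only the weight of a single path and the bound (P1). This is why the absence of an exact solution was no obstacle, and why the melting point and the asymptotic width of $T$ are explicit.

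Several questions remain. For $\Delta\ne0$ we have no closed form for $\tau$ outside the fully frozen cases, so the arctic curve is characterized by \eqref{eq:MA} and \eqref{eq:criterion} rather than by an elementary formula. We have not shown that $T$ touches each side at a single point, nor studied the regularity of $h$ inside $T$ or the central facet expected for $\Delta<-1$. Finally, for $\Delta>1$ the curves in Theorem~\ref{thm:six}(iii) have a straight piece at two of the corners, and the proof of Theorem~\ref{thm:lattice} does not cover this case.

\end{document}
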